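\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Standing Assumption}}
\newtheorem*{thm:intro-borel}{Theorem \ref{thm:borel}}
\newtheorem*{thm:intro-proj}{Theorem \ref{thm:projective}}

\newcommand{\rca}{\mathbf{RCA_0}}
\newcommand{\aca}{\mathbf{ACA_0}}
\newcommand{\atr}{\mathbf{ATR_0}}
\newcommand{\zfc}{\mathbf{ZFC}}
\newcommand{\N}{\mathbb N}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\even}{\mathrm{Even}}
\newcommand{\odd}{\mathrm{Odd}}
\newcommand{\res}{\!\restriction\!}

\title{Determinacy as a Well-Ordering Principle}
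\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Girard's order $2^X$ consists of the descending sequences in a linear order $X$. We consider sequences with pointers, whose entries come from a dilator and only have to descend along certain subsequences. This yields a computable linear order $\Theta(D,Z)$ for each dilator $D$ and each well-order $Z$. We prove over $\rca$ that all these orders are well-founded if and only if Borel determinacy holds. With Girard's ptykes in the place of dilators, the same construction characterises $\Pi^1_n$-determinacy for each $n\geq 1$. In particular, the existence of sharps is equivalent to a well-ordering principle, and second-order arithmetic with projective determinacy is axiomatised by such principles.
\end{abstract}

\maketitle

\section{Introduction}

A well-ordering principle says that a certain computable construction sends well-founded input to a well-order. Statements of this form can be equivalent to strong set existence axioms. The prototype is due to Girard \cite[Theorem~5.4.1]{girard87} (see also \cite{hirst}): over $\rca$, arithmetical comprehension holds precisely if
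\begin{equation*}
2^X=\{\langle x_0,\dots,x_{m-1}\rangle\,|\,x_0>_X\dots>_X x_{m-1}\}
\end{equation*}
is well-ordered lexicographically for every well-order $X$. Many other $\Pi^1_2$-statements have been characterised in this way (see \cite{marcone-montalban,rathjen-survey}). Freund \cite{freund-bh,freund-computable} reached the next level of complexity by admitting dilators as input. He proved that $\Pi^1_1$-comprehension is equivalent to his Bachmann-Howard principle, as conjectured by Rathjen and Montalb\'an. He also expressed the hope that every natural $\Pi^1_3$-statement corresponds to a meaningful principle of the same type. Freund and Rathjen \cite{freund-rathjen} have since treated $\Pi^1_1$-transfinite recursion, and Freund \cite{freund-pilot} has used Girard's ptykes to characterise a $\Pi^1_4$-statement, namely $\Pi^1_2$-induction.

All these axioms are provable in second-order arithmetic. An obvious test for Freund's hope is Borel determinacy, a $\Pi^1_3$-theorem of Martin \cite{martin-borel} that requires uncountably many iterations of the power set, by work of Friedman \cite{friedman}. Beyond it lie the levels of projective determinacy, which have the strength of large cardinals. We show that each of these axioms is equivalent to a well-ordering principle. The principles come from a single construction, which generalises $X\mapsto 2^X$.

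The idea is to relax the condition that a sequence must descend. For this purpose we borrow a notion from the game semantics of Coquand \cite{coquand} and of Hyland and Ong~\cite{hyland-ong}:

\begin{definition}\label{def:dialogue}
A dialogue of length $l\leq\omega$ consists of the moves $k<l$ and a function $p$. To each move $k>0$ this function assigns a move $p(k)\in V_k$ whose parity differs from that of $k$. Here the views $V_k$ are given by
\begin{equation*}
V_0=\emptyset,\qquad V_1=\{0\},\qquad V_k=V_{p(k-1)}\cup\{p(k-1),k-1\}\quad\text{for $k\geq 2$}.
\end{equation*}
The thread of $k$ consists of the moves $k,p(k),p(p(k)),\dots,0$.
\end{definition}

One should think of two players, Even and Odd, who move in turn. Move $k$ is a reply to move $p(k)$. A player forgets what has happened between one of his moves and the reply to it. By induction, $V_k$ is closed under $p$ and consists of moves below $k$.

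A forest is a set $F\subseteq\N$ with a partial parent function $b:F\to F$ such that $b(s)<s$ holds whenever $b(s)$ is defined. We write $[F]$ for its Kleene-Brouwer order: each node lies below its ancestors, and other pairs of nodes are compared by the first numbers at which the paths leading to them differ. Recall that a dilator \cite{girard-pi2} is an endofunctor of linear orders that preserves direct limits, pullbacks and well-foundedness (see Section~\ref{sect:ptykes} for details). Our central notion is the following:

\begin{definition}\label{def:debate}
Consider a dilator $D$ and a linear order $Z$. A $(D,Z)$-debate is a dialogue with the following data:
\begin{enumerate}[label=(\roman*)]
\item Each move $k$ may have a bound $b(k)$. This is an earlier move of the same parity on the thread of $k$.
\item Any two moves $i,j$ of different parity on a common thread have a rank $r(i,j)=r(j,i)\in Z$. If both have a bound, then $r(i,j)<_Z r(b(i),b(j))$.
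\item Each move $k$ has a clock $c_k\in D([F_k])$, where $F_k$ is the forest of those moves in $V_k$ whose parity differs from that of $k$, with parent function $b$. For $k\geq 2$ we demand
\begin{equation*}
c_k<c_{p(k-1)},
\end{equation*}
where the right side is mapped into $D([F_k])$ via the inclusion $F_{p(k-1)}\subseteq F_k$.
\end{enumerate}
Let $\Theta(D,Z)$ be the set of finite $(D,Z)$-debates, ordered as follows. Each debate lies below its proper initial segments. Debates that first differ at move $k$ are compared by a numerical code of $p(k)$ and $b(k)$, then lexicographically by the ranks $r(i,k)$ with $i<k$, and finally by $c_k$.
\end{definition}

The order $\Theta(D,Z)$ is computable from $D$ and $Z$. As an example, put $p(k)=0$ for odd $k$ and $p(k)=k-1$ for even $k>0$, and let $D$ be constant. The clock conditions become $c_1>c_3>c_5>\dots$ and $c_0>c_2,c_4,\dots$, so that we recover the descending sequences that make up $2^X$. For general pointers, a player can return to an earlier view and hence to a larger clock. Our first main result reads as follows:

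\begin{thm:intro-borel}
The following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item Borel determinacy.
\item The order $\Theta(D,Z)$ is well-founded for every dilator $D$ and well-order $Z$.
\end{enumerate}
\end{thm:intro-borel}

If $Z$ is required to have a single element, then (ii) becomes equivalent to $\Pi^1_1$-comprehension and thus to the Bachmann-Howard principle (Proposition~\ref{prop:pi11}). So the parameter $Z$ leads from Freund's theorem to iterated power sets. We also obtain an exact characterisation of $\Sigma^0_k$-determinacy for each $k\geq 2$ (Theorem~\ref{thm:arithmetical}).

A principle with dilators as input has complexity $\Pi^1_3$. By Shoenfield absoluteness it passes from the universe to $L$, where analytic determinacy fails. To continue we thus need input of higher type. Well-orders and dilators are the first two levels in Girard's hierarchy of $n$-ptykes. In Definition~\ref{def:higher-debate} we take the clocks from ptykes, omit the ranks, and obtain computable orders $\Theta_n(D,P)$.

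\begin{thm:intro-proj}
For each $n\geq 0$, the following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item $\Pi^1_{n+1}$-determinacy.
\item The order $\Theta_n(D,P)$ is well-founded for every $(n+1)$-ptyx $D$ and every $(n+2)$-ptyx $P$.
\end{enumerate}
\end{thm:intro-proj}

Together with known results of set theory, this turns the existence of sharps and of mice with finitely many Woodin cardinals into well-ordering principles. The restriction to computable input for $n=0$ is equivalent to the existence of $0^\#$. Over $\rca$, the principles for all $n$ yield precisely full second-order arithmetic with projective determinacy.

Two remarks may help to place these results. First, the completeness properties of dilators and ptykes make it easy to convert any statement of the right complexity into some artificial well-ordering principle. The point of our theorems is that $\Theta$ and $\Theta_n$ are elementary combinatorial constructions, which take no formula or payoff set as input. Secondly, we do not give an ordinal analysis. Our orders are Kleene-Brouwer orders of explicit trees, and we do not provide normal forms as in the Bachmann-Howard notation system.

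Let us mention the closest earlier work. Coquand \cite{coquand} has proved that debates between well-founded strategies terminate. Bounds on the length of such interactions are due to Clairambault \cite{clairambault-skeletons} and Aschieri \cite{aschieri}. Clairambault \cite{clairambault-fixpoints} has also studied termination under the winning conditions that arise from least and greatest fixed points. Games in which one player may retract moves appear in the work of Blass \cite{blass} as well. We are not aware of an earlier equivalence between termination and determinacy. On the side of $\Pi^1_n$-logic, the construction of ptykes from trees goes back to Girard (see \cite{girard-ressayre,girard-normann}). Measurable dilators (see \cite{jeon}) give a different link with determinacy, in the form of a sufficient condition that involves measures.

The proof proceeds as follows. An infinite debate is itself a game tree, in which the children of a move are the replies to it. A winning strategy in this tree produces an infinite view of the other player, along which the clocks descend. Since the strategy is winning, the dilator or ptyx is evaluated at a well-founded argument, which is impossible. For the converse we start with an undetermined game. As in \cite{freund-bh}, the failure of a search gives rise to a dilator or ptyx. In our case there are two searches, one for a winning strategy of each player. Each of them can answer the queries of the other, and their interaction is an infinite debate. This interaction takes the place of cut elimination, which is why the argument is short.

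Section~\ref{sect:ptykes} collects the necessary facts about ptykes. The two halves of the argument are given in Sections~\ref{sect:strategies} and~\ref{sect:search}. We apply them to Borel games in Section~\ref{sect:borel} and to projective games in Section~\ref{sect:projective}.

\section{Ptykes and Labelled Forests}\label{sect:ptykes}

We present ptykes through their normal forms, which is convenient in second-order arithmetic. For background on the latter we refer to \cite{simpson}.

\begin{definition}\label{def:ptyx}
We define $n$-preptykes and their embeddings by recursion on $n$. Each preptyx $A$ has an underlying set $\tr(A)\subseteq\N$, and it is called finite if this set is. A $0$-preptyx is a linear order, with the usual notion of embedding. An $(n+1)$-preptyx $P$ consists of a set $\tr(P)$, a finite $n$-preptyx $d_t$ for each $t\in\tr(P)$, called the shape of $t$, and a linear order on
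\begin{equation*}
P(A)=\{(t,e)\,|\,t\in\tr(P)\text{ and }e:d_t\to A\text{ is an embedding}\}
\end{equation*}
for each $n$-preptyx $A$. We require the following:
\begin{enumerate}[label=(\roman*)]
\item Each embedding $f:A\to B$ induces an order embedding $(t,e)\mapsto(t,f\circ e)$ of $P(A)$ into $P(B)$.
\item We have $(t,e)\leq(t,e')$ if $e(s)\leq_A e'(s)$ holds for all $s\in\tr(d_t)$.
\end{enumerate}
For $n=0$ the relation $\leq_A$ is the order of $A$. For $n>0$ it is defined between elements $s,s'$ of equal shape $d$, by comparing $(s,\id_d)$ and $(s',\id_d)$ in $A(d)$. An embedding $P\to Q$ is an injection $g:\tr(P)\to\tr(Q)$ that preserves shapes, such that $(t,e)\mapsto(g(t),e)$ is an order embedding $P(A)\to Q(A)$ for each $A$.

A $0$-ptyx is a well-order. An $(n+1)$-preptyx $P$ is an $(n+1)$-ptyx if $P(A)$ is a well-order for every $n$-ptyx $A$. A dilator is a $1$-ptyx.
\end{definition}

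Embeddings preserve $\leq_A$, so a finite preptyx has no non-trivial automorphisms. We fix a representative of each isomorphism type of finite preptykes and take all shapes from these representatives. We write $A\subseteq B$ if the inclusion of $\tr(A)$ into $\tr(B)$ is an embedding. Each subset of $\tr(B)$ determines such an $A$, and increasing chains of preptykes have unions. A preptyx that embeds into a ptyx is a ptyx.

By (i), the comparison of $(t,e)$ and $(t',e')$ depends only on the configuration formed by the ranges of $e$ and $e'$. An induction on $n$ shows that there are only finitely many such configurations for given shapes, and that they can be listed effectively. The axioms concern at most three terms at a time. Hence finite preptykes are coded by numbers, arbitrary ones are coded by sets, and $P(A)$ is computable from $P$ and $A$. The statement that $A$ is an $n$-ptyx is $\Pi^1_{n+1}$.

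Condition (ii) is Girard's monotonicity condition. It is not needed for our results on dilators, which thus apply verbatim to the dilators of \cite{freund-bh}.

\begin{assumption}
The number $n$ is fixed in the meta theory. From here to the end of Section~\ref{sect:search} we work in $\aca$. Every number codes a finite sequence. The code of a sequence is at least its length and exceeds the codes of its proper initial segments.
\end{assumption}

\begin{lemma}\label{lem:finite}
The following holds:
\begin{enumerate}[label=(\alph*)]
\item Every finite $n$-preptyx is a ptyx.
\item If $A$ is an $n$-ptyx, then $\leq_A$ well-orders the elements of any given shape (all elements if $n=0$).
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims are clear for $n=0$. Claim (b) for $n+1$ follows from (a) for $n$, because the relevant elements are compared in $A(d)$ for a finite $n$-preptyx $d$. To get (a) for $n+1$, let $P$ be finite and suppose that $(t_i,e_i)$ descends in $P(A)$ for an $n$-ptyx $A$. We may assume that all $t_i$ are equal to some $t$. By monotonicity, each pair $i<j$ admits an $s\in\tr(d_t)$ with $e_j(s)<_A e_i(s)$. Ramsey's theorem yields an infinite set on which the same $s$ works for all pairs. This contradicts (b) for $n$.
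\end{proof}

The Kleene-Brouwer order has an analogue at each type:

\begin{definition}\label{def:forest}
A $0$-forest is a forest $F$, and $[F]$ is its Kleene-Brouwer order. For $n>0$, an $n$-forest is a forest $F$ in which each node $s$ has a finite $(n-1)$-preptyx $K_s$ as label, with $K_{b(s)}\subseteq K_s$ when $s$ has a parent. In this case $[F]$ is the $n$-preptyx with $\tr([F])=F$ and
\begin{equation*}
[F](A)=\{(s,e)\,|\,s\in F\text{ and }e:K_s\to A\text{ is an embedding}\}.
\end{equation*}
To define the order, let $s_0,\dots,s_m=s$ be the path from a root to $s$, and identify $(s,e)$ with the sequence of pairs $(s_i,e\res K_{s_i})$. These sequences carry the Kleene-Brouwer order. Two entries are compared first by their nodes, as numbers, and then lexicographically by the values of their embeddings, with respect to $\leq_A$. Here the arguments are listed in numerical order.

A branch of a forest is an infinite sequence that starts at a root and in which each node is the parent of the next. A branch of an $n$-forest is called proper if $n=0$ or if the union of its labels is a ptyx.
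\end{definition}

Conditions (i) and (ii) of Definition~\ref{def:ptyx} hold for $[F]$, since embeddings preserve $\leq_A$ and the lexicographic order extends the pointwise one. If $F'\subseteq F$ is closed under parents, then we have $[F']\subseteq[F]$. An increasing renumbering of the nodes and of the elements of the labels induces an isomorphism of preptykes.

\begin{lemma}\label{lem:branch}
For an $n$-forest $F$, the preptyx $[F]$ is a ptyx if and only if $F$ has no proper branch.
\end{lemma}
\begin{proof}
For $n=0$ this is \cite[Lemma~V.1.3]{simpson}. Let $n>0$. If $s_0,s_1,\dots$ is a proper branch and $A$ is the union of its labels, then the pairs $(s_i,K_{s_i}\hookrightarrow A)$ descend in $[F](A)$.

Conversely, suppose that $[F](A)$ contains a descending sequence for a ptyx $A$. By Lemma~\ref{lem:finite} the possible entries are well-ordered. An induction on $i$ thus shows that the $i$-th entry is eventually defined and constant along the descending sequence. The limit entries $(s_i,e_i)$ yield a branch of $F$ with compatible embeddings $e_i:K_{s_i}\to A$. So the union of the labels embeds into $A$, and the branch is proper.
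\end{proof}

We will need the completeness of ptykes in a continuous form:

\begin{lemma}\label{lem:normal-form}
Let $\varphi(y)$ be a $\Pi^1_{n+1}$-formula with a variable $y\in\N^\N$ and possibly with parameters. There are $n$-forests $F_y$ with set of nodes $\N$ such that
\begin{equation*}
\varphi(y)\quad\Leftrightarrow\quad\text{``$F_y$ has no proper branch''},
\end{equation*}
and such that the parent and the label of node $m$ are computable from $y\res(m+1)$ and the parameters.
\end{lemma}
\begin{proof}
We view the nodes as finite sequences $u$, with length $|u|\leq u$. For $n=0$ we write $\varphi(y)$ as $\forall_z\exists_l\,\theta(y\res l,z\res l)$ with a bounded formula $\theta$ (see \cite[Lemma~V.1.4]{simpson}). If $u$ is non-empty and $\theta(y\res l,u\res l)$ fails for all $l\leq|u|$, then the parent of $u$ results from deleting its last entry. Otherwise $u$ has no parent. Branches correspond to counterexamples $z$, as required.

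For the step we write $\varphi(y)$ as $\forall_z\neg\psi(y,z)$ with $\psi$ of complexity $\Pi^1_{n+1}$. Combining $y$ and $z$ pointwise, we obtain $n$-forests $F'_{y,z}$ for $\psi$. The part of $F'_{y,z}$ with nodes below $l$ depends only on $y\res l$ and $z\res l$. Let $F_y$ be the tree of all finite sequences. The label of $u$ is $[F']$, where $F'$ is the finite part determined by $y\res|u|$ and $u$. The union of the labels along a branch $z$ is $[F'_{y,z}]$. By Lemma~\ref{lem:branch}, this branch is proper precisely if $\psi(y,z)$ holds.
\end{proof}

\section{From Strategies to Descending Clocks}\label{sect:strategies}

In this section we introduce debates of higher type. We then show that a suitable strategy in the tree of an infinite debate leads to a contradiction.

By a tree we mean a forest with a single root. We write $p$ for its parent function, so that every non-empty dialogue is a tree. The thread of a node consists of the node and its ancestors. A subtree is a set that is closed under $p$. Branches of trees are called plays. The nodes of even and odd depth belong to the players Even and Odd, respectively. In a dialogue, the depth of move $k$ has the parity of $k$.

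A strategy for a player is a subtree $\Sigma$ that contains the root, all children of his own nodes in $\Sigma$, and exactly one child of each node in $\Sigma$ that belongs to his opponent. So a strategy never lacks a move, although it may be finite.

\begin{definition}\label{def:decoration}
We consider two kinds of decorations of a tree. For each of them we define safe plays, as well as a preptyx $S_\pi(V)$ for each player $\pi$ and subtree $V$.
\begin{enumerate}[label=(\alph*)]
\item In a two-sided decoration, each node may have a bound $b(k)$, which is an ancestor that belongs to the same player. Thus the nodes of each player form a forest under $b$. We put $S_\pi(V)=[F]$, where $F$ consists of the nodes in $V$ that belong to the opponent of $\pi$. A play is safe for a player if it contains no branch of his forest.
\item In a decoration of level $n$, only the nodes of Even may have bounds, and they carry labels that turn them into an $n$-forest under $b$. We put $S_\odd(V)=[F]$, where $F$ consists of the nodes of Even in $V$. Next, we view $V$ as an $(n+1)$-forest with parent function $p$, where a node with thread $W$ has label $S_\odd(W)$. We then put $S_\even(V)=[V]$. A play is safe for Even if it contains no proper branch of Even's forest. Otherwise it is safe for Odd.
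\end{enumerate}
A strategy is called safe if all plays in it are safe for its owner.
\end{definition}

If $V$ is finite, then so is $S_\pi(V)$. For subtrees $V\subseteq V'$ we have $S_\pi(V)\subseteq S_\pi(V')$.

\begin{lemma}\label{lem:safe}
The preptyx $S_\pi(V)$ is a ptyx if and only if every play in $V$ is safe for the opponent of $\pi$.
\end{lemma}
\begin{proof}
The nodes on a branch under $b$ have increasing threads. If they lie in $V$, then the union of these threads is a play in $V$. Together with Lemma~\ref{lem:branch}, this proves the claim for two-sided decorations and for $S_\odd$ at level $n$. By the same lemma, $S_\even(V)$ at level $n$ is a ptyx precisely if there is no play $y$ in $V$ for which $S_\odd(y)$ is a ptyx. By the case already treated, this says that no play in $V$ is safe for Even, so that all are safe for Odd.
\end{proof}

Note that the clocks in Definition~\ref{def:debate} are elements of $D(S_\pi(V_k))$, where $\pi$ is the player who makes move $k$. The version of higher type has the same form:

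\begin{definition}\label{def:higher-debate}
Consider an $(n+1)$-preptyx $D$ and an $(n+2)$-preptyx $P$. A $(D,P)$-debate of level $n$ is a dialogue with a decoration of level $n$ and with clocks
\begin{equation*}
c_k\in D(S_\odd(V_k))\quad\text{for odd $k$},\qquad c_k\in P(S_\even(V_k))\quad\text{for even $k$},
\end{equation*}
such that $c_k<c_{p(k-1)}$ holds for $k\geq 2$, via the inclusion $V_{p(k-1)}\subseteq V_k$. Let $\Theta_n(D,P)$ be the set of finite debates of this kind. Each debate lies below its proper initial segments. Debates that first differ at move $k$ are compared by a numerical code of the pointer, bound and label of this move, and then by $c_k$.
\end{definition}

We now treat both kinds of debates at once. Write $C_\pi$ for the preptyx that provides the clocks of player $\pi$. So we have $C_\even=C_\odd=D$ in Definition~\ref{def:debate}, and $C_\even=P$ and $C_\odd=D$ in Definition~\ref{def:higher-debate}.

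\begin{lemma}\label{lem:kb}
Assume that $C_\even$ and $C_\odd$ are ptykes and that $Z$, if present, is a well-order. Then the order of finite debates is well-founded if and only if there is no infinite debate.
\end{lemma}
\begin{proof}
The initial segments of an infinite debate descend. For the converse, note that $S_\pi(V_k)$ is finite and determined by the moves before $k$. By Lemma~\ref{lem:finite}, the order $C_\pi(S_\pi(V_k))$ is well-founded. So the possible next moves of a finite debate are well-ordered. As in the proof of Lemma~\ref{lem:branch}, each move is eventually constant along a descending sequence, and the limit is an infinite debate.
\end{proof}

The following is the first half of our argument. It does not use the ranks.

\begin{proposition}\label{prop:sound}
Consider an infinite debate for which $C_\even$ and $C_\odd$ are ptykes. Then neither player has a safe strategy in the decorated tree of this debate.
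\end{proposition}
\begin{proof}
Suppose that $\Sigma$ is a safe strategy, and let $\pi$ be the opponent of its owner. We construct moves $k_0<k_1<\dots$ of $\pi$ with
\begin{equation*}
V_{k_i}\cup\{k_i\}\subseteq\Sigma\qquad\text{and}\qquad p(k_{i+1}-1)=k_i.
\end{equation*}
If $\pi$ is Even, put $k_0=0$. If $\pi$ is Odd, put $k_0=1$. In the latter case $\Sigma$ contains all children of the root, and in particular the move $1$.

Given $k_i$, let $j$ be the child of $k_i$ in $\Sigma$. Since the debate is infinite, we can put $k_{i+1}=j+1$. This is a move of $\pi$ with view
\begin{equation*}
V_{k_{i+1}}=V_{k_i}\cup\{k_i,j\}\subseteq\Sigma.
\end{equation*}
Its parent lies in this view and belongs to the owner of $\Sigma$. Hence we get $k_{i+1}\in\Sigma$, which completes the construction.

The union $V$ of the views $V_{k_i}$ is a subtree of $\Sigma$. By Lemma~\ref{lem:safe}, the preptyx $S_\pi(V)$ is a ptyx. Hence $C_\pi(S_\pi(V))$ is well-founded. But the clock condition gives $c_{k_{i+1}}<c_{k_i}$, so that the images of the $c_{k_i}$ descend in this order.
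\end{proof}

\section{From Search Trees to Debates}\label{sect:search}

We now prove a converse of the previous result. Fix a decorated tree $T$. Each player will search for a strategy of his opponent, by asking for the reply to each of his own possible moves.

\begin{definition}
An inquiry of player $\pi$ is a finite or infinite sequence $t_0,t_1,\dots$ in $T$ in which $t_0$, if present, is the root, and which satisfies the following for $j>0$:
\begin{enumerate}[label=(\roman*)]
\item If $j$ has the parity of $\pi$, then $t_j$ is the least node that differs from $t_0,\dots,t_{j-1}$ and is a child of some $t_i$ for which $i<j$ has the other parity.
\item If $j$ has the other parity, then $t_j$ is any child of $t_{j-1}$.
\end{enumerate}
The entries whose index has the parity of $\pi$ are called questions, and the others are called answers. A finite inquiry is pending if its length has the parity of $\pi$.
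\end{definition}

The entries of an inquiry are distinct. They form a subtree, in which each node is listed after its ancestors. By transferring the decoration of $T$ to the indices, we can view each inquiry $u$ as a decorated tree on an initial segment of $\N$. In particular $S_\pi(u)$ is defined, and it grows when $u$ is extended.

\begin{lemma}\label{lem:inquiry}
Consider an inquiry of $\pi$ that is infinite, or that is pending and has no extension. Then its entries form a strategy for the opponent of $\pi$.
\end{lemma}
\begin{proof}
The inquiry is non-empty, so it contains the root. The questions are the listed nodes of $\pi$. Exactly one child of each question is listed, namely the next entry. It remains to see that every child $t$ of an answer is listed. In the finite case, a missing $t$ would allow us to extend the inquiry. In the infinite case, all later questions would be smaller than a missing $t$, which is impossible because they are distinct.
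\end{proof}

The search tree $I_\pi$ of player $\pi$ consists of the codes of his pending inquiries. The parent of an inquiry of length at least two is obtained by deleting the last two entries. The label of $u$ is $S_\pi(u)$. In the two-sided case both search trees are $1$-forests. At level $n$ we get an $(n+1)$-forest $I_\odd$ and an $(n+2)$-forest $I_\even$. They are computable from the decorated tree $T$.

\begin{lemma}\label{lem:search-ptyx}
If the opponent of $\pi$ has no safe strategy in $T$, then $I_\pi$ has no proper branch.
\end{lemma}
\begin{proof}
A branch of $I_\pi$ is an infinite inquiry $u$, and the union of its labels is $S_\pi(u)$. If this is a ptyx, then Lemma~\ref{lem:safe} shows that all plays in $u$ are safe for the opponent of $\pi$. By Lemma~\ref{lem:inquiry}, the opponent has a safe strategy.
\end{proof}

Let us make the two searches interact:

\begin{proposition}\label{prop:complete}
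Assume that neither player has a safe strategy in $T$. Then there is an infinite decorated dialogue with clocks in ptykes $C_\even$ and $C_\odd$ that are computable from $T$. In the two-sided case we can achieve $C_\even=C_\odd$. Moreover, there is a map $t$ from the dialogue to $T$ that sends each thread isomorphically onto a thread of $T$, preserving the decoration.
\end{proposition}
\begin{proof}
At level $n$ we put $C_\pi=[I_\pi]$. In the two-sided case we put $C_\even=C_\odd=[I_\even\cup I_\odd]$. The union is disjoint, as the lengths of the inquiries differ in parity. By Lemmas~\ref{lem:branch} and~\ref{lem:search-ptyx} we obtain ptykes.

We define $p(k)$ and $t(k)\in T$ by recursion on $k$. For $k>0$ we ensure that $t(k)$ is a child of $t(p(k))$. Writing $\pi$ for the player who makes move $k$, we also maintain the following condition:
\begin{itemize}
\item[($*$)] The values of $t$ on $V_k$, listed by increasing argument, form a pending inquiry $u_k$ of $\pi$, and $t(k)$ is the next question.
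\end{itemize}
Let $t(0)$ be the root, with $u_0$ empty. For $k=1$ we have $V_1=\{0\}$, so that $u_1$ is a pending inquiry of Odd. Now let $k\geq 2$ and $j=p(k-1)$. Then $j$ is an earlier move of the same player $\pi$, and $V_k$ results from $V_j$ by appending $j$ and $k-1$. By ($*$) for $j$, the node $t(j)$ is the question that follows $u_j$. As $t(k-1)$ is a child of $t(j)$, it is a legal answer. So $u_k$ is again a pending inquiry of $\pi$.

For $k\geq 1$, suppose that $u_k$ had no extension. Then Lemma~\ref{lem:inquiry} would give a finite strategy for the opponent of $\pi$. It would be safe, because it contains no plays. So there is a next question, which we call $t(k)$. It is a child of an answer $t(v)$ with $v\in V_k$, and we put $p(k)=v$. The moves in a view alternate in parity, beginning with $0$. Hence $v$ and $k$ have different parity, and we have constructed an infinite dialogue.

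The map $t$ sends the thread of $k$ bijectively onto the thread of $t(k)$. We use these bijections to transfer bounds and labels from $T$ to the dialogue. The increasing enumeration of $V_k$ is then an isomorphism of decorated trees from $u_k$ to $V_k$. It induces an isomorphism $e_k:S_\pi(u_k)\to S_\pi(V_k)$. We define
\begin{equation*}
c_k=(u_k,e_k)\in C_\pi(S_\pi(V_k)).
\end{equation*}
For $k\geq 2$ and $j=p(k-1)$, the inquiry $u_k$ is a child of $u_j$ in $I_\pi$, and $e_k$ extends~$e_j$. By Definition~\ref{def:forest} this yields $c_k<c_j$, as required.
\end{proof}

Any further data on $T$ that concern single threads can be transferred along $t$ as well. In particular, if $T$ has ranks in $Z$ as in Definition~\ref{def:debate}(ii), then we obtain an infinite $(D,Z)$-debate.

\section{Borel Determinacy}\label{sect:borel}

We first fix our conventions on games. Two players choose numbers $y(0),y(1),\dots$ in turn. As $y(m)$ is chosen at depth $m+1$ of the game tree, we call the first player Odd and the second player Even. For a class $\Gamma$ of formulas with parameters, $\Gamma$-determinacy states that one of the players has a winning strategy whenever Even's winning condition is in $\Gamma$. It makes no difference which player begins, since we can add an initial move that is ignored.

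Over $\rca$ we take Borel determinacy in the form of $\Delta^1_1$-determinacy, which concerns $\Pi^1_1$-conditions that are equivalent to $\Sigma^1_1$-conditions. By a theorem of Steel, open determinacy is equivalent to $\atr$ over $\rca$ \cite[Theorem~V.8.7]{simpson}. So all determinacy axioms considered below imply $\atr$. Over the latter, $\Delta^1_1$-determinacy amounts to the determinacy of coded Borel sets (see \cite[Section~V.3]{simpson}).

Given a tree and a set $A$ of its plays, we get an associated game. The players name nodes, beginning with a child of the root. The first player who fails to name a child of the previous node loses. If there is no such player, then Even wins precisely if the play lies in $A$. A winning strategy in this game yields a strategy in the sense of Section~\ref{sect:strategies}, all of whose plays are won by its owner.

In the other direction, we turn formulas into decorations as follows:

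\begin{definition}\label{def:represent}
Suppose that each node of a tree, other than the root, carries a number, so that each play determines a sequence $y\in\N^\N$. Let $\varphi$ be $\Pi^1_{n+1}$, with forests $F_y$ as in Lemma~\ref{lem:normal-form}. To represent $\varphi$ on the nodes of Even, we let the node at depth $2m+2$ of a play take the role of node $m$ in $F_y$. Its bound and label are then determined by its thread. The root has no bound and an empty label. To represent a $\Pi^1_1$-formula on the nodes of Odd, we use depth $2m+1$ in the same way.
\end{definition}

If $\varphi$ is represented on the nodes of a player, then a play is safe for this player precisely if $\varphi(y)$ holds. The next result allows us to lower the base theory to $\rca$.

\begin{lemma}\label{lem:aca}
Over $\rca$, arithmetical comprehension follows if $\Theta(D,1)$ is well-founded for all dilators $D$, and also if $\Theta_n(D,P)$ is well-founded for all ptykes $D,P$.
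\end{lemma}
\begin{proof}
Let $X$ be a well-order. Add two elements $0<1$ below $X$ to get a well-order~$W$. Let $D$ and $P$ be constant with value $W$, which means that the underlying set is $W$ and all shapes are empty. These are ptykes.

To $\langle x_0,\dots,x_{m-1}\rangle\in 2^X$ we assign a debate of length $2m+2$, with $p(k)=0$ for odd $k$ and $p(k)=k-1$ for even $k>0$. There are no bounds, and all labels and ranks are trivial. The clocks of Odd are $x_0,\dots,x_{m-1},0$. Those of Even are $1,0,\dots,0$. As observed in the introduction, the clock conditions are satisfied.

The debates for two different sequences first differ in a clock of Odd, and the lexicographically smaller sequence has the smaller clock. So $2^X$ embeds into a well-order. We conclude by Girard's theorem from the introduction.
\end{proof}

We can now prove our first main result:

\begin{theorem}\label{thm:borel}
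The following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item Borel determinacy.
\item The order $\Theta(D,Z)$ is well-founded for every dilator $D$ and well-order $Z$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i), so that $\atr$ is available. By Lemma~\ref{lem:kb} it suffices to refute the existence of an infinite $(D,Z)$-debate. Given such a debate, call a play $y$ ranked if there is a function $f$ from the odd moves on $y$ into $Z$ such that $f(j)<f(b(j))$ holds whenever $j$ has a bound.

This property is $\Delta^1_1$. Indeed, by transfinite recursion along $Z$, let $H_z$ be the set of odd moves $j$ on $y$ such that every move $j'$ on $y$ with $b(j')=j$ lies in $\bigcup_{z'<z}H_{z'}$. Then $y$ is ranked precisely if each odd move on $y$ lies in some $H_z$. The hierarchy exists and is unique, so that it can be quantified either existentially or universally.

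A ranked play is safe for Odd, as $Z$ is well-founded. We claim that every other play is safe for Even. So assume that $y$ contains a branch $i_0,i_1,\dots$ of Even's forest, and put
\begin{equation*}
f(j)=\min\nolimits_Z\{r(i_m,j)\,|\,m\in\N\}
\end{equation*}
for each odd move $j$ on $y$. If $j$ has a bound, pick $m$ with $f(b(j))=r(i_m,b(j))$. Due to $b(i_{m+1})=i_m$ we get
\begin{equation*}
f(j)\leq r(i_{m+1},j)<r(i_m,b(j))=f(b(j)).
\end{equation*}
Hence $y$ is ranked, which proves the claim.

Consider the game on the tree of the debate in which Even wins the plays that are not ranked. It is determined by (i). A winning strategy for either player is safe, contrary to Proposition~\ref{prop:sound}.

Now assume (ii), so that Lemma~\ref{lem:aca} provides $\aca$. Consider a game in which the winning conditions of Even and Odd are complementary $\Pi^1_1$-formulas $\varphi$ and $\psi$. Let $T$ be the tree of all finite sequences, where each node carries its last entry. Represent $\varphi$ on the nodes of Even and $\psi$ on the nodes of Odd. Then the safe strategies are the winning ones.

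To define ranks, let $G$ consist of the pairs $\langle s,t\rangle$ of an even and an odd node of $T$ that lie on a common thread. The parent of $\langle s,t\rangle$ is $\langle b(s),b(t)\rangle$, provided that both bounds exist. Suppose that $G$ had a branch $\langle s_i,t_i\rangle$. Since $s_i$ and $t_i$ are comparable for each $i$, the two increasing sequences would converge to the same play $y$. This play would contain branches of both players' forests, so that $\varphi(y)$ and $\psi(y)$ would both fail. Hence $G$ has no branch, and $Z=[G]$ is a well-order. The values $r(s,t)=\langle s,t\rangle$ satisfy the condition in Definition~\ref{def:debate}(ii).

If the game was not determined, then Proposition~\ref{prop:complete} would yield a dilator $D$ and an infinite $(D,Z)$-debate. This contradicts (ii).
\end{proof}

For $Z=1$, the condition on ranks says that at most one player has moves with bounds on any given thread. This case has the strength of the Bachmann-Howard principle:

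\begin{proposition}\label{prop:pi11}
Over $\rca$, the order $\Theta(D,1)$ is well-founded for every dilator $D$ if and only if $\Pi^1_1$-comprehension holds.
\end{proposition}
\begin{proof}
Assume $\Pi^1_1$-comprehension and suppose that there is an infinite $(D,1)$-debate. Consider the game on its tree in which Even wins the plays that contain an odd move with a bound. These plays contain no even move with a bound, so they are safe for Even. The other plays are safe for Odd. Even wins precisely if he is not the first to move illegally and if, at some finite stage, Odd is the first to move illegally or has legally named a move with a bound. This is the conjunction of a $\Pi^0_1$-condition and a $\Sigma^0_1$-condition. By a theorem of Tanaka \cite[Theorem~VI.5.4]{simpson}, such games are determined under $\Pi^1_1$-comprehension. This contradicts Proposition~\ref{prop:sound}, and we conclude by Lemma~\ref{lem:kb}.

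For the converse we may use $\aca$. By \cite[Lemma~VI.1.1]{simpson}, it suffices to form the set of $m$ for which $T_m$ has a path, for a given sequence of trees $T_m\subseteq\N^{<\omega}$. Consider the following tree of positions. Odd chooses $m$, and Even then appoints one of the two players as builder. From now on, the builder must extend a sequence in $T_m$ by one entry per move, while the other player can only pass. The bound of a pass is the previous move of the same player, and there are no other bounds. So we have ranks in $Z=1$, and each play is safe for the builder only.

By Proposition~\ref{prop:complete}, one player has a safe strategy. This cannot be Odd: if his strategy chooses $m$, then it produces a path of $T_m$ when he is the builder, and Even can follow that path as builder. So Even has a safe strategy. When it appoints Even, it produces a path of $T_m$. When it appoints Odd, there is no path, since Odd could follow it. Hence the strategy computes the desired set.
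\end{proof}

To capture individual levels of the Borel hierarchy, we replace the ranks by a fixed rule for the bounds. For $k\geq 2$, choose a computable bijection $\N^k\to\N$ with $\langle m_1,\dots,m_k\rangle\geq m_k$, and let $\varphi_k(x)$ be the $\Sigma^0_k$-formula
\begin{equation*}
\exists_{m_1}\forall_{m_2}\cdots Q_{m_k}\ x(\langle m_1,\dots,m_k\rangle)=1.
\end{equation*}
Consider dialogues in which each move after the first carries a bit. The bounds are determined by representing $\varphi_k$ on the moves of Even and $\neg\varphi_k$ on the moves of Odd. There are no ranks, and the clocks are as in Definition~\ref{def:debate}. Let $\Theta^k(D)$ be the order of these finite debates, where the bit is included in the code of a move.

\begin{theorem}\label{thm:arithmetical}
For $k\geq 2$, the theory $\rca$ proves that $\Sigma^0_k$-determinacy holds if and only if $\Theta^k(D)$ is well-founded for every dilator $D$.
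\end{theorem}
\begin{proof}
The proofs of Lemmas~\ref{lem:kb} and~\ref{lem:aca} apply to these debates as well. In the latter, all bits are set to zero and the bounds are the prescribed ones. So we may work in $\aca$ and consider infinite debates.

In such a debate, a play with bits $x$ is safe for Even if $\varphi_k(x)$ holds, and safe for Odd otherwise. In the associated game, the winning condition of Even is a $\Sigma^0_k$-condition, due to $k\geq 2$. So $\Sigma^0_k$-determinacy contradicts Proposition~\ref{prop:sound}.

Conversely, any $\Sigma^0_k$-condition on $y$ can be written as
\begin{equation*}
\exists_{m_1}\forall_{m_2}\cdots Q_{m_k}\ \theta(y\res m_k,m_1,\dots,m_k)
\end{equation*}
with a bounded formula $\theta$. In the tree of finite sequences, let each node of depth $\langle m_1,\dots,m_k\rangle+1$ carry the truth value of the corresponding instance of $\theta$. Decorate the tree by representing $\varphi_k$ and $\neg\varphi_k$ with respect to these bits. Then safe strategies are winning. If there are none, Proposition~\ref{prop:complete} yields a dilator and an infinite debate of the required kind, where the bits are transferred along $t$.
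\end{proof}

For $k\geq 4$ these principles are unprovable in full second-order arithmetic, by a result of Martin (see \cite{montalban-shore}).

\section{Projective Determinacy}\label{sect:projective}

All ingredients for our second main result are now in place.

\begin{theorem}\label{thm:projective}
For each $n\geq 0$, the following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item $\Pi^1_{n+1}$-determinacy.
\item The order $\Theta_n(D,P)$ is well-founded for every $(n+1)$-ptyx $D$ and every $(n+2)$-ptyx $P$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both statements imply arithmetical comprehension, by Steel's theorem and Lemma~\ref{lem:aca}, respectively. Assume (i) and suppose that (ii) fails. Lemma~\ref{lem:kb} gives an infinite debate of level $n$ with clocks in ptykes. By Lemma~\ref{lem:safe}, a play $y$ in its tree is safe for Even precisely if $S_\odd(y)$ is an $n$-ptyx. This is a $\Pi^1_{n+1}$-condition, and all other plays are safe for Odd. So the game in which each player wins his safe plays is determined. A winning strategy contradicts Proposition~\ref{prop:sound}.

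Now assume (ii) and let $\varphi$ be a $\Pi^1_{n+1}$-condition for Even. Representing $\varphi$ on the nodes of Even, we obtain a decoration of level $n$ on the tree of finite sequences. A play is safe for Even if it satisfies $\varphi$, and safe for Odd otherwise. If the game was not determined, then Proposition~\ref{prop:complete} would provide an $(n+1)$-ptyx $D$, an $(n+2)$-ptyx $P$ and an infinite $(D,P)$-debate. Its initial segments would descend in $\Theta_n(D,P)$, against (ii).
\end{proof}

Taken together, these principles account for all comprehension axioms as well:

\begin{corollary}
Over $\rca$, the statements in Theorem~\ref{thm:projective}(ii) for all $n$ axiomatise full second-order arithmetic with projective determinacy.
\end{corollary}
\begin{proof}
It remains to recall why projective determinacy implies comprehension for an arbitrary formula $\varphi(m)$. Let Odd choose $m$, and let Even win if he replies with the truth value of $\varphi(m)$. Odd has no winning strategy, and a winning strategy for Even computes $\{m\,|\,\varphi(m)\}$. Full induction follows by induction for sets.
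\end{proof}

In set theory we obtain characterisations of large cardinal axioms. As usual, $M_n^\#(x)$ denotes the least active mouse over $x$ with $n$ Woodin cardinals, so that $M_0^\#(x)$ is $x^\#$.

\begin{corollary}
The following is provable in $\zfc$:
\begin{enumerate}[label=(\alph*)]
\item The order $\Theta_n(D,P)$ is well-founded for all ptykes $D,P$ of the appropriate types if and only if $M_n^\#(x)$ exists and is $\omega_1$-iterable for every real $x$.
\item The order $\Theta_0(D,P)$ is well-founded for all computable dilators $D$ and computable $2$-ptykes $P$ if and only if $0^\#$ exists.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) The right side is equivalent to $\Pi^1_{n+1}$-determinacy. For $n=0$ this is due to Martin \cite{martin-analytic} and Harrington \cite{harrington}. For $n>0$ it is due to Neeman \cite{neeman} and Woodin (see \cite{msw}).

(b) For a $\Pi^1_1$-condition without parameters, the decorated tree in the proof of Theorem~\ref{thm:projective} is computable. So are the ptykes from Proposition~\ref{prop:complete}. Hence the left side implies lightface $\Pi^1_1$-determinacy, which yields $0^\#$ by \cite{harrington}.

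Conversely, suppose that there is an infinite debate for computable ptykes $D$ and~$P$. By absoluteness there is one in $L$. The game on its tree is $\Pi^1_1$ in a constructible real. If $0^\#$ exists, then this real has a sharp, and the game is determined by \cite{martin-analytic}. This contradicts Proposition~\ref{prop:sound}.
\end{proof}

We conclude with two questions. By Proposition~\ref{prop:pi11} and Freund's theorem, the orders $\Theta(D,1)$ lead to the same principle as the Bachmann-Howard fixed points. Can one translate between the two constructions by explicit embeddings? And does such a translation extend to collapsing functions that describe $\Theta(D,Z)$ for larger $Z$? A positive answer would provide notation systems of the traditional kind for the strength of Borel determinacy.

\end{document}
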